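# Infinitely many topological types of real structures in one complex deformation class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that deformation finiteness for real structures fails in every dimension at least three, even for smooth rational projective varieties. The threefold $(\mathbb P^1)^3$ has smooth projective degenerations whose real loci are the lens spaces $L(4k,1)$, for all $k\ge1$. Using the orbifold fundamental group, we also give aspherical counterexamples in dimension three. With the same tool we construct a single compact complex fivefold carrying infinitely many real structures whose real loci are pairwise not homotopy equivalent.

## 1. Introduction

A *real structure* on a compact complex manifold $X$ is an antiholomorphic involution $\sigma$. Its *real locus* is the fixed set $X^\sigma$, also written $X(\mathbb R)$. Complex deformation equivalence is the equivalence relation generated by being fibres of a proper holomorphic submersion over a connected base. Real deformation equivalence is defined using families with real structure. It preserves the diffeomorphism type of the real locus.

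The following problem has been studied by Degtyarev, Itenberg and Kharlamov [DIK1, DIK2, Kh].

> **Deformation finiteness.** Do the real structures on the members of one complex deformation class form only finitely many real deformation classes?

### Previous results

The known answers are positive.

- Finiteness is classical for curves. It holds for varieties of general type, and Kharlamov [Kh, §3.2] states it for all Kähler surfaces. See [DIK2] for the status of the elliptic and irrational ruled cases.
- Degtyarev, Itenberg and Kharlamov [DIK1] proved it for hyperkähler manifolds of every dimension.
- Frediani [F] proved it for primary Kodaira surfaces, which are not Kähler. Her method, introduced with Catanese in [CF], reads the topology of a real structure from its orbifold fundamental group.

A fixed projective manifold can have infinitely many *non-isomorphic* real structures. This is due to Lesieutre [Le], to Dinh–Oguiso [DO] for surfaces, and to Dinh–Oguiso–Yu [DOY] for rational surfaces. These results do not distinguish the real structures topologically. Laszlo and Viterbo [LV] raised the question of finiteness of the *diffeomorphism types* of real forms. Dubouloz, Freudenburg and Moser-Jauslin [DFM] found an affine fourfold with infinitely many non-homeomorphic, non-compact real loci. To my knowledge no compact example was known, either on a fixed manifold or in a fixed deformation class.

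### New results

**Theorem 1.**

(a) *For every $k\ge1$ there is a smooth projective family over $\mathbb A^1_{\mathbb C}$ with the following properties. Its fibres over $t\neq0$ are isomorphic to $(\mathbb P^1)^3$. Its fibre $X_k$ over $0$ has a real structure for which $X_k$ is rational over $\mathbb R$ and $X_k(\mathbb R)$ is the lens space $L(4k,1)$.*

(b) *Let $S$ be any smooth real projective surface and let $e\in H^2(S(\mathbb R);\mathbb Z)$. Then $S\times\mathbb P^1$ degenerates in the same way to a smooth real projective threefold whose real locus is the oriented circle bundle over $S(\mathbb R)$ with Euler class $8e$.*

The real locus of $X_k\times(\mathbb P^1)^{d-3}$ has fundamental group $\mathbb Z/4k\times\mathbb Z^{d-3}$. This answers the problem negatively.

**Corollary.** *For every $d\geq3$, the complex deformation class of $(\mathbb P^1)^d$ contains infinitely many real deformation classes of smooth rational projective varieties.*

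By (b), finiteness also fails for $S\times\mathbb P^1$ whenever $S(\mathbb R)$ has an orientable component. Three is the least dimension in which infinitely many real loci can occur. Indeed, the Smith–Thom inequality bounds the mod 2 Betti numbers of the real locus, and in dimension at most two this leaves finitely many manifolds.

If non-Kähler manifolds are allowed, no deformation is needed.

**Theorem 2.** *In every dimension $d\ge5$ there is a compact connected complex manifold $X$ with real structures $\sigma_1,\sigma_2,\dots$ whose real loci are pairwise not homotopy equivalent. For $d=5$ there is moreover a finite abelian group $F$ such that, for all odd $n$, the odd torsion of $H_3(X^{\sigma_n};\mathbb Z)$ is $F\oplus\mathbb Z/n$.*

Finiteness also fails for close three-dimensional analogues of Kodaira surfaces. For $m\geq1$, let $\mathrm{Nil}_m$ be the torus bundle over the circle with monodromy $\left(\begin{smallmatrix}1&0\\ m&1\end{smallmatrix}\right)$. Its first homology is $\mathbb Z^2\oplus\mathbb Z/m$.

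**Theorem 3.** *There is a deformation class of compact aspherical complex threefolds that contains, for each $n\geq1$, a real threefold with real locus $\mathrm{Nil}_1\sqcup\mathrm{Nil}_n\sqcup\mathrm{Nil}_{n+1}$. The orbifold fundamental groups of these real threefolds are pairwise non-isomorphic.*

Theorems 2 and 3 use the method of [CF, F]: components of the real locus come from involutions in the orbifold fundamental group, and are computed from their centralizers. In Theorem 3 the components are circle bundles whose Euler numbers are invisible to the complex deformation class. Theorem 1 produces the same phenomenon in projective geometry, through an explicit degeneration of vector bundles.

One question is not settled here: the Laszlo–Viterbo question for projective manifolds of bounded complex degree (see [Kh, §3.2]). The manifold of Theorem 2 is not Kähler, and Theorem 1 gives no bound on the degrees of the $X_k$.

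**Notation.** Let $E=\mathbb C/(\mathbb Z+\mathbb Z(\tfrac12+i))$ and $A=E\times E$. Complex conjugation $c$ acts on both, and it commutes with the action of $\mathrm{GL}_2(\mathbb Z)$ on $A$. We have $E^c=\mathbb R/\mathbb Z$, so $T:=A^c=\mathbb R^2/\mathbb Z^2$.

## 2. The orbifold fundamental group

The orbifold fundamental group of $(X,\sigma)$ is the group of all lifts of $\mathrm{id}$ and $\sigma$ to the universal cover of $X$. It is an extension
$$1\to\pi_1(X)\to\pi_1^{\rm orb}(X,\sigma)\to\mathbb Z/2\to1 .$$
The next lemma is the procedure of [F, §4], stated so that it also applies to intermediate covers.

**Lemma 4.** *Let a group $\hat\Gamma$ act properly discontinuously on a manifold $U$, and let $\Gamma$ be a subgroup of index two acting freely. Let $\sigma$ be the induced involution of $X=U/\Gamma$. Then*
$$X^\sigma=\bigsqcup_{\tau}U^\tau/C_\Gamma(\tau),$$
*where $\tau$ runs over the $\Gamma$-conjugacy classes of involutions in $\hat\Gamma\setminus\Gamma$, and $C_\Gamma(\tau)$ is the centralizer. Each piece is open and closed in $X^\sigma$.*

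*Proof.* A point of $U$ lies over $X^\sigma$ exactly when it is fixed by some $\tau\in\hat\Gamma\setminus\Gamma$. Since $\Gamma$ acts freely, this $\tau$ is unique and $\tau^2=1$. So the preimage of $X^\sigma$ is the disjoint, locally finite union of the closed sets $U^\tau$. An element $\gamma\in\Gamma$ maps $U^\tau$ onto $U^{\gamma\tau\gamma^{-1}}$, and the formula follows. ∎

## 3. Proof of Theorem 3

**The deformation class.** Let $C=\mathbb H/\Delta$ be a compact Riemann surface of genus two. Let $\xi:\Delta\to\mathbb Z$ be a surjection, that is, a primitive class in $H^1(C;\mathbb Z)$. Put
$$X(C,\xi)=(\mathbb H\times A)/\Delta,\qquad \delta(p,z_1,z_2)=(\delta p,\ z_1,\ z_2+\xi(\delta)z_1).$$
This is a principal $E$-bundle over $C\times E$, with universal cover $\mathbb H\times\mathbb C^2$.

The mapping class group surjects onto $\mathrm{Sp}_4(\mathbb Z)$, which is transitive on primitive vectors. Hence every pair $(C,\xi)$ has a marking under which $\xi$ becomes one fixed class $\xi_0$. Performing the construction with $\xi_0$ on the universal curve over Teichmüller space gives a connected holomorphic family containing every $X(C,\xi)$.

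**The real structures.** Take a real curve $(C,\sigma_C)$ of genus two with three ovals. The quotient $P=C/\sigma_C$ is a pair of pants. The orbifold fundamental group $\hat\Delta$ of $(C,\sigma_C)$ acts on $\mathbb H$ with quotient $P$. Let $\epsilon:\hat\Delta\to\mathbb Z/2$ be the homomorphism with kernel $\Delta$.

Choose a map $P\to\mathbb R/\mathbb Z$ with degrees $1$, $n$ and $-n-1$ on the three boundary circles. Lift the composite $\mathbb H\to P\to\mathbb R/\mathbb Z$ to a function $\ell:\mathbb H\to\mathbb R$. Then
$$\xi(\delta)=\ell(\delta p)-\ell(p)$$
is independent of $p$ and defines a homomorphism $\hat\Delta\to\mathbb Z$. It takes the values $1,n,-n-1$ on the elements of $\Delta$ represented by the ovals. In particular $\xi|_\Delta$ is surjective.

The action of $\Delta$ on $\mathbb H\times A$ extends to $\hat\Delta$ by
$$\delta(p,z_1,z_2)=\big(\delta p,\ c^{\epsilon(\delta)}(z_1,\ z_2+\xi(\delta)z_1)\big).$$
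This defines a real structure on $X(C,\xi)$.

**The real locus.** The involutions of $\hat\Delta$ are reflections in geodesics. By Lemma 4 applied to $C$, they form three $\Delta$-conjugacy classes, and their centralizers in $\Delta$ are the infinite cyclic groups generated by the ovals. A reflection $\tau$ has $\xi(\tau)=0$, so its fixed set in $\mathbb H\times A$ is the product of a geodesic with $T$. By Lemma 4, the real locus is $\mathrm{Nil}_1\sqcup\mathrm{Nil}_n\sqcup\mathrm{Nil}_{n+1}$.

**The orbifold fundamental groups.** The group $\pi_1(X(C,\xi))$ is torsion-free. So every involution $\tau\in\pi_1^{\rm orb}$ lies outside it, and has centralizer $\langle\tau\rangle\times C_{\pi_1}(\tau)$.

Such a $\tau$ acts on $\mathbb H\times\mathbb C^2$ as the product of a reflection and a real affine involution. Its fixed set is therefore nonempty and contractible. By Lemma 4, the groups $C_{\pi_1^{\rm orb}}(\tau)/\langle\tau\rangle$ are exactly the fundamental groups of the three components. Hence the abstract group $\pi_1^{\rm orb}$ determines $n$. ∎

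## 4. Proof of Theorem 2

We construct a real manifold $(Y,\sigma)$ containing real elliptic curves $Z_n$ that are all equivalent under holomorphic automorphisms of $Y$. Their blow-ups are then real forms of one complex manifold. The idea of producing real forms by blowing up so as to shrink the automorphism group comes from [Le].

### 4.1. Construction

Let $D$ be a compact right-angled regular dodecahedron in hyperbolic 3-space. Let $W$ be the discrete group generated by the reflections in its faces. It acts simply transitively on the tiles of the resulting tiling. Its defining relations say that each generator has order two and that the generators of adjacent faces commute.

Let $G=\mathrm{PSL}_2(\mathbb C)$, let $\Gamma=W\cap G$, and let $\epsilon:W\to\mathbb Z/2$ be the orientation character.

Choose a face $D_0$, a face $D_1$ adjacent to it, and the face $D_2$ opposite to $D_0$. Then $D_2$ is adjacent to neither $D_0$ nor $D_1$. Call the corresponding reflections $s,s_1,s_2$. Choose coordinates in which $s$ is complex conjugation on the sphere at infinity, so that $sgs=\bar g$ for $g\in G$.

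Define $\theta:W\to\mathrm{GL}_2(\mathbb Z)$ by
$$\theta(s_1)=J:=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\theta(s_2)=\begin{pmatrix}1&0\\1&-1\end{pmatrix},$$
sending the other ten generators, including $s$, to the identity. Both matrices are involutions, and $D_1,D_2$ are not adjacent, so the relations hold. The element $\gamma=s_2s_1\in\Gamma$ satisfies
$$\theta(\gamma)=\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$

Let $W$ act on $U=G\times A$ by
$$w\cdot(g,a)=\big(s^{\epsilon(w)}gw^{-1},\ \theta(w)c^{\epsilon(w)}a\big).$$
This action is properly discontinuous. The subgroup $\Gamma$ acts freely, holomorphically and cocompactly, and the other elements act antiholomorphically. So $Y=U/\Gamma$ is a compact connected complex fivefold with the real structure
$$\sigma[g,a]=[\bar g,ca].$$

The group $G$ acts holomorphically on $Y$ by left multiplication. Consider the elliptic curves
$$Z_n=\{[1,(z,nz)]:z\in E\}\subset Y,\qquad n\in\mathbb Z .$$
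Each is preserved by $\sigma$. Since $\gamma[1,a]=[\gamma,a]=[1,\theta(\gamma)a]$, we have $\gamma^nZ_0=Z_n$.

Put
$$X=\mathrm{Bl}_{Z_0}Y .$$
The real structure $\gamma^{-n}\sigma\gamma^n$ preserves $Z_0$, so it lifts to a real structure $\sigma_n$ on $X$. The automorphism $\gamma^n$ induces an isomorphism
$$(X,\sigma_n)\cong(\mathrm{Bl}_{Z_n}Y,\sigma).\tag{1}$$

The nonzero right-invariant holomorphic 1-forms on $G$ give non-closed holomorphic 1-forms on $X$, so $X$ is not Kähler.

### 4.2. The real locus

Apply Lemma 4 to the involution $s\in W$. Its fixed set is $U^s=\mathrm{PGL}_2(\mathbb R)\times T$.

Let $W_0$ be generated by the reflections in the five faces adjacent to $D_0$. The $W_0$-translates of the pentagon $D_0$ tile the plane fixed by $s$. So the tiles having a face in this plane are the translates of $D$ under $\langle s\rangle\times W_0$. By simple transitivity,
$$C_W(s)=\langle s\rangle\times W_0 .$$

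The element $ss_1\in C_\Gamma(s)$ exchanges the two components of $\mathrm{PGL}_2(\mathbb R)$. The stabilizer in $C_\Gamma(s)$ of the component $\mathrm{PSL}_2(\mathbb R)$ is $\Gamma_0=W_0\cap G$, a cocompact Fuchsian group. Among the five generators of $W_0$, only $s_1$ has nontrivial image under $\theta$. Hence $\theta(\Gamma_0)=\{1,J\}$.

Lemma 4 now gives $Y^\sigma=N\sqcup N'$, where $N'$ is a closed manifold, possibly disconnected, and
$$N=(\mathrm{PSL}_2(\mathbb R)\times T)/\Gamma_0 .$$
Thus $N$ is a $T$-bundle with a zero section over the closed, orientable, aspherical 3-manifold $M=\mathrm{PSL}_2(\mathbb R)/\Gamma_0$. Its fundamental group is
$$\Pi=\mathbb Z^2\rtimes\pi_1(M),$$
where $\pi_1(M)$ acts through a surjection onto $\{1,J\}$. Both $\pi_1(M)$ and $\Pi$ are torsion-free.

The real locus of $Z_n$ is a circle $K_n$ in a fibre of $N\to M$. Its class is $v_n=(1,n)\in\mathbb Z^2$, and its normal bundle in $N$ is trivial. By (1),
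$$X^{\sigma_n}\cong N_n\sqcup N',\tag{2}$$
where $N_n$ is the real blow-up of $N$ along $K_n$. Concretely, $N_n$ is obtained by replacing a tube $S^1\times B^4$ around $K_n$ with $S^1\times R$, where $R$ is the mapping cylinder of $S^3\to\mathbb{RP}^3$.

### 4.3. Fundamental groups

Removing a submanifold of codimension four does not change the fundamental group. So van Kampen's theorem gives
$$\pi_1(N_n)=\Pi*_{\langle v_n\rangle}\big(\langle v_n\rangle\times\langle j\rangle\big),\qquad j^2=1 .$$

Every involution in an amalgam is conjugate into a factor. Since $\Pi$ is torsion-free, every involution is conjugate to $j$. Edge stabilizers in the Bass–Serre tree are torsion-free, so $j$ fixes exactly one vertex. Its centralizer is therefore the stabilizer of that vertex, namely $\langle v_n\rangle\times\langle j\rangle$.

The quotient of $\pi_1(N_n)$ by the subgroup generated by the centralizers of all involutions is thus
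$$\Pi/\langle\!\langle v_n\rangle\!\rangle=\big(\mathbb Z^2/\langle(1,n),(1,-n)\rangle\big)\rtimes\pi_1(M)\cong\mathbb Z/2n\rtimes\pi_1(M).$$
For $n\geq1$ this group has exactly $2n$ elements of finite order. So the groups $\pi_1(N_n)$ are pairwise non-isomorphic. In (2), the manifold $N'$ has finitely many components and does not depend on $n$. Hence the real loci are pairwise not homotopy equivalent.

For $d>5$ take $X\times(\mathbb P^1)^{d-5}$. The fundamental group of each real component is multiplied by $\mathbb Z^{d-5}$. This factor centralizes $j$, so the quotient above is unchanged and the same argument applies.

### 4.4. Homology

Let $\Lambda=\mathbb Z[\tfrac12]$. The map $S^3\to\mathbb{RP}^3$ is a $\Lambda$-homology equivalence, so $H_*(R,\partial R;\Lambda)=0$. Excision and Poincaré–Lefschetz duality give
$$H_3(N_n;\Lambda)\cong H_3(N\setminus K_n;\Lambda)\cong H^2(N,K_n;\Lambda^\omega).$$
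Here $\omega$ is the orientation character of $N$. Since $M$ is orientable, $\omega$ is the determinant of the monodromy.

By universal coefficients, the torsion of the last group is isomorphic to that of $H_1(N,K_n;\Lambda^\omega)$. Since $H_0(K_n;\Lambda^\omega)=\Lambda$ is torsion-free, this is the torsion of $H_1(N;\Lambda^\omega)/\Lambda[K_n]$.

The semidirect product decomposition of $\Pi$ gives
$$H_1(N;\Lambda^\omega)=H_1(M;\Lambda^\omega)\oplus(\mathbb Z^2\otimes\Lambda^\omega)_{\pi_1(M)} .$$
The second summand is the module of coinvariants of $-J$ on $\Lambda^2$. The second coordinate identifies it with $\Lambda$, and $[K_n]$ is the element $n$ of this summand. Therefore
$$\operatorname{Tors}H_3(N_n;\Lambda)\cong\operatorname{Tors}H_1(M;\Lambda^\omega)\oplus\Lambda/n\Lambda .$$
Adding the fixed contribution of $N'$ completes the proof. ∎

## 5. Proof of Theorem 1

Euler numbers of plane bundles over $S^2$ were used to distinguish affine real forms in [DFM]. Their bundles on the projective quadric are $\mathcal O(n,0)\oplus\mathcal O(0,n)$, whose projectivizations have different Chern numbers for different $n\ge0$. We instead construct real bundles of unbounded Euler number that are complex limits of the *trivial* bundle. Specialization to unstable bundles is a classical topic, see [St], but we prove everything we need.

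### 5.1. Limits of the trivial bundle

Let $L$ be a line bundle on a smooth complex projective variety $S$. Suppose that $f,g\in H^0(L)$ and $h\in H^0(L^4)$ have no common zero. Then
$$V(f,g,h)=\operatorname{coker}\Big(L^{-3}\xrightarrow{(f,g,h)}L^{-2}\oplus L^{-2}\oplus L\Big)$$
is a vector bundle of rank two.

**Proposition 5.** *Suppose that $h=w^2+af+bg$ with $w\in H^0(L^2)$ and $a,b\in H^0(L^3)$. Then there is an algebraic vector bundle $\mathcal V$ on $S\times\mathbb A^1$ that is trivial over $t\neq0$ and restricts to $V(f,g,h)$ at $t=0$.*

*Proof.* The automorphism $(x,y,z)\mapsto(x,y,z+ax+by)$ of $L^{-2}\oplus L^{-2}\oplus L$ shows that $V(f,g,w^2)\cong V(f,g,h)$. So we may assume $h=w^2$.

Write $\mathbf s=(f,g)^{T}$ and $\lambda(v)=gv_1-fv_2$, so that $\lambda(\mathbf s)=0$. On $S\times\mathbb A^1$ define
$$M_\pm:\mathcal O^2\to\mathcal O^2\otimes L^2,\qquad M_\pm v=\lambda(v)\,\mathbf s\pm tw\,v .$$
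Then $M_+M_-=M_-M_+=-t^2w^2$. Put
$$\mathcal V=\{v\in\mathcal O^2:\ M_+v\equiv0\bmod t^2\}.$$
This coherent sheaf equals $\mathcal O^2$ where $t\ne0$.

In the following local computations we trivialize $L$. The sheaf $\mathcal V$ contains the image of $M_-$. It also contains $t\mathbf s$, because $M_+(t\mathbf s)=t^2w\mathbf s$.

*Step 1: $\mathcal V$ is locally free.* The open sets $\{w\ne0\}$ and $\{\mathbf s\ne0\}$ cover $S\times\mathbb A^1$.

On $\{w\neq0\}$, the equation $M_+v=t^2y$ gives $v=-w^{-2}M_-y$. Thus $M_-:\mathcal O^2\to\mathcal V$ is surjective. It is injective because $M_+M_-=-t^2w^2$.

On $\{\mathbf s\ne0\}$, choose locally a vector $\mathbf e$ with $\lambda(\mathbf e)=1$. Then $(\mathbf e,\mathbf s)$ is a frame of $\mathcal O^2$, and
$$M_+(x\mathbf e+y\mathbf s)=twx\,\mathbf e+(x+twy)\,\mathbf s .$$
This vanishes modulo $t^2$ exactly when $x\equiv-twy \bmod t^2$. So $\mathcal V$ has the basis
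$$t^2\mathbf e,\qquad M_-\mathbf e=\mathbf s-tw\,\mathbf e .$$

*Step 2: the central fibre.* Let $V_0=\mathcal V/t\mathcal V$, and write $[v]$ for the class of $v$. The map $M_-$ induces
$$\beta:L^{-2}\oplus L^{-2}\to V_0 .$$
Define $\alpha:L\to V_0$ by
$$\alpha=[t^2\mathbf e]\quad\text{on }\{\mathbf s\ne0\},\qquad\alpha=w^{-1}[t\mathbf s]\quad\text{on }\{w\neq0\}.$$

We check that $\alpha$ is well defined. The first expression does not depend on $\mathbf e$, because $t^2\mathbf s\in t\mathcal V$. If the local frame of $L$ is multiplied by a unit, both expressions are multiplied by that unit. Finally, the identity
$$t\mathbf s=w\,t^2\mathbf e+t\,M_-\mathbf e$$
shows that the two expressions agree on the overlap, and that $[t\mathbf s]=w\alpha$ everywhere.

It follows that
$$\beta(f,g)=[M_-\mathbf s]=-w[t\mathbf s]=-w^2\alpha .$$
So $(\beta,\alpha)$ factors through $V(f,g,w^2)$. It is surjective by the local bases of Step 1. A surjection between vector bundles of rank two is an isomorphism. ∎

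Thus $\mathbb P(\mathcal V)\to\mathbb A^1$ is a smooth projective family. Its fibres over $t\ne0$ are $S\times\mathbb P^1$, and its central fibre is $\mathbb P(V(f,g,h))$.

### 5.2. The real locus

Suppose that $S,L,f,g,h$ are real. **The section $w$ need not be real.** The central fibre then has a real structure, although the family need not have one.

Assume that the real line bundle $L(\mathbb R)$ over $S(\mathbb R)$ is trivialized. Then $f,g,h$ become real functions on $S(\mathbb R)$, and they define
$$\Phi=\frac{(f,g,h)}{\|(f,g,h)\|}:S(\mathbb R)\to S^2 .$$
Let $\mu$ be the orientation class in $H^2(S^2;\mathbb Z)$.

**Lemma 6.** *The real locus of $\mathbb P(V(f,g,h))$ is the oriented circle bundle over $S(\mathbb R)$ with Euler class $4\Phi^*\mu$.*

*Proof.* The real points of $V(f,g,h)$ form the plane bundle $\mathbb R^3/\mathbb R\Phi\cong\Phi^*TS^2$, which has Euler class $2\Phi^*\mu$. The real locus of the projectivization is the quotient of the unit circle bundle by $\pm1$. Taking this quotient doubles the Euler class. ∎

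### 5.3. Proof of (a)

Let $Q=\{x^2+y^2+z^2=u^2\}\subset\mathbb P^3$ and $L=\mathcal O(1)$. Take
$$f=x,\qquad g=y,\qquad h=u^3z,\qquad w=\frac{u(u+iz)}{1+i}.$$
At a point of $Q$ with $x=y=0$ we have $z=\pm u\neq0$. So $f,g,h$ have no common zero. On $Q$,
$$w^2=\frac{u^2(u^2-z^2+2iuz)}{2i}=h+\frac{u^2}{2i}(x^2+y^2),$$
so the hypothesis of Proposition 5 holds. The section $u$ trivializes $L$ over $Q(\mathbb R)=S^2$, and $\Phi$ is the identity.

As a real surface, $Q$ is $\mathbb P^1\times\mathbb P^1$ with the real structure $(p,q)\mapsto(\bar q,\bar p)$. The morphism $(p,q)\mapsto(p^k,q^k)$ is real. On $Q(\mathbb R)=\{(p,\bar p)\}$ it has degree $k$.

Pull back $L,f,g,h,w$ by this morphism. The hypothesis of Proposition 5 still holds, and now $\Phi$ has degree $k$. Let $X_k$ be the resulting $\mathbb P^1$-bundle over $Q$.

By Proposition 5, $X_k$ is a degeneration of $Q\times\mathbb P^1\cong(\mathbb P^1)^3$. By Lemma 6, its real locus is the circle bundle over $S^2$ with Euler number $4k$, which is $L(4k,1)$. Finally, $X_k$ is the projectivization of a real vector bundle over a quadric with a real point, so it is rational over $\mathbb R$. ∎

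### 5.4. Proof of (b)

Consider the map
$$\psi:\mathbb R^3\setminus0\to\mathbb R^3\setminus0,\qquad\psi(x,y,z)=(xy,\ z,\ x^8-y^8).$$
Its coordinates have the same signs as those of $(2xy,z,x^2-y^2)$, so the two maps are linearly homotopic in $\mathbb R^3\setminus 0$. Up to a permutation of coordinates, the latter map is $(\zeta,z)\mapsto(\zeta^2,z)$ with $\zeta=x+iy$. Hence $\psi$ has degree $2\varepsilon$ for some $\varepsilon=\pm1$.

By Hopf's theorem there is a continuous map $\varphi:S(\mathbb R)\to S^2$ with $\varphi^*\mu=\varepsilon e$.

Embed $S$ in a projective space over $\mathbb R$, and let $r$ be the sum of the squares of the coordinates. By the Stone–Weierstrass theorem, for some $m\geq1$ there are real homogeneous polynomials $f_1,f_2,g$ of degrees $2m,2m,4m$ such that
$$(f_1/r^m,\ f_2/r^m,\ g/r^{2m})$$
is at distance less than $\tfrac12$ from $\varphi$ on $S(\mathbb R)$.

Since $S$ is a surface, the triples without a common complex zero on $S$ form a nonempty Zariski open set. After a small real perturbation, we may assume that $(f_1,f_2,g)$ belongs to it.

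Let $L=\mathcal O_S(4m)$, trivialized over $S(\mathbb R)$ by $r^{2m}$. Put
$$f=f_1f_2,\qquad h=f_1^8-f_2^8,\qquad w=f_1^4+if_2^4 .$$
If $f=h=0$ then $f_1=f_2=0$, so $f,g,h$ have no common zero. Also $w^2=h+2if^4$. By Proposition 5, $\mathbb P(V(f,g,h))$ is a degeneration of $S\times\mathbb P^1$.

The map $\Phi$ is homotopic to the normalization of $\psi\circ\varphi$, so $\Phi^*\mu=2e$. By Lemma 6, the real locus is the circle bundle with Euler class $8e$. ∎
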